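\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sone}{\mathbb S^1}
\newcommand{\eps}{\varepsilon}
\newcommand{\usc}{u^{\mathrm{sc}}}
\newcommand{\ir}{\mathrm{i}}
\newcommand{\dr}{\mathrm{d}}
\newcommand{\Dom}{\mathcal D}
\newcommand{\bc}{\mathbf c}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Homogeneous convex domains that are non-scattering\\ to all orders for a prescribed incident wave}
\author{Claude}
\date{Autonomous unpublished manuscript}

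\begin{document}
\maketitle

\begin{abstract}
A strictly convex homogeneous planar medium scatters every plane wave, and at high frequency its cross-section is expected to be about twice its width. We show that, when the refractive index exceeds one, the cross-section is not even bounded below by a power of the wave number $k$. Take any smooth domain with positive curvature, any constant index greater than one, and any polynomially bounded family of incident waves. We construct domains that converge to the given one in $C^\infty$ as $k\to\infty$ and whose far-field patterns are $O(k^{-N})$ for every $N$. Consequently, a generic smooth convex domain is invisible in this sense to a given plane wave along a sequence of wave numbers. Other far-field patterns compatible with conservation of energy can be prescribed in the same way. The construction couples the incident wave to a whispering gallery mode through a minute corrugation of the boundary.
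\end{abstract}

{\footnotesize\tableofcontents}

\section{Statement of the problem and main results}

\subsection{Exact and approximate non-scattering}

This paper asks how weakly a homogeneous penetrable body can scatter a wave that is given in advance. Let $\Omega\subset\R^2$ be a bounded domain, let the constant $\sigma>0$, $\sigma\neq1$, be the square of its refractive index, and put $n_\Omega=\sigma$ in $\Omega$ and $n_\Omega=1$ elsewhere. An \emph{incident field} at wave number $k>0$ is an entire solution $v$ of $(\Delta+k^2)v=0$. It generates a unique scattered field $\usc\in H^2_{\mathrm{loc}}(\R^2)$ with
\begin{equation}\label{eq:scattering}
(\Delta+k^2n_\Omega)(v+\usc)=0\quad\text{in }\R^2,
\qquad
\lim_{r\to\infty}\sqrt r\,(\partial_r-\ir k)\usc=0,
\end{equation}
where $r=|x|$ and the limit is uniform in $x/r$. A solution $z$ of the Helmholtz equation near infinity that obeys the last condition is called \emph{radiating}. Its far-field pattern $z^\infty$ is defined by
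\[
z(x)=r^{-1/2}e^{\ir kr}\left(z^\infty(x/r)+O(r^{-1})\right).
\]
We write $u^\infty(\Omega,k,v)$ for the far-field pattern of $\usc$, and measure far-field patterns in $L^2(\Sone)$. For a plane wave $v=e^{\ir kd\cdot x}$, $d\in\Sone$, the number $\|u^\infty\|^2$ is the total scattering cross-section.

The domain is \emph{non-scattering} for $v\ne0$ if $u^\infty=0$. This is a rare event. The wave number has to be a transmission eigenvalue, corners prevent it \cite{BPS}, and a Lipschitz boundary must be analytic wherever $v\neq0$ \cite{CV,SS}; see \cite{CCH,CVsurvey} for surveys. Disks were for a long time the only known homogeneous examples. Cakoni and Levitin \cite{CL} have recently obtained non-circular ones by bifurcation. Their domains are close to a disk, $\sigma$ lies in a short interval near $5.3$, and each domain is shown not to scatter the radial wave $J_0(k|x|)$ at one wave number.

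Most other results on prescribed incident waves point in the opposite direction. Hovsepyan and Vogelius \cite{HV} proved that a strictly convex homogeneous domain scatters every plane wave at every wave number; see also \cite{HVan,H}. For the Herglotz waves
\begin{equation}\label{eq:herglotz}
v_{g,k}(x)=\frac1{2\pi}\int_0^{2\pi}g(\varphi)e^{\ir kx\cdot(\cos\varphi,\sin\varphi)}\,\dr\varphi
\end{equation}
with a fixed regular density $g$, several classes of non-circular domains have only finitely many non-scattering wave numbers \cite{VX21,VX25,X}.

These theorems say that a far-field pattern is not zero. To know whether the body can be detected, one needs a lower bound. Such bounds are available for media with corners \cite{BL}. For smooth bodies at high frequency one expects a large lower bound, because the body casts a shadow. The cross-section of a smooth strictly convex impenetrable obstacle tends to twice its geometric cross-section \cite{MT}, and the same limit, known as the extinction paradox, is the classical prediction for transparent bodies \cite{vdH}. Small far fields do occur at transmission eigenvalues, for Herglotz approximations of the eigenfunctions \cite{CCH}, but there the body dictates the incident wave.

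We prove that for $\sigma>1$ there is no such lower bound, whatever the incident wave. Invisibility up to an error smaller than every power of $k$ can be achieved at all large wave numbers by a $C^\infty$-small deformation of any domain with positive curvature. For a generic domain it occurs, with no deformation, at infinitely many wave numbers. To our knowledge, no fixed homogeneous body was previously known whose cross-section tends to zero along a sequence $k\to\infty$.

\subsection{Main results}

Let $\Dom$ be the set of bounded convex planar domains whose boundary is $C^\infty$ and has positive curvature. Support functions identify $\Dom$ with an open subset of $C^\infty(\Sone;\R)$, so $\Dom$ is a Baire space. A family of functions indexed by $k\ge1$ is \emph{polynomially bounded} on an open set if on each compact subset it is bounded by $Ck^C$ for some $C$. Plane waves have this property, as do the waves \eqref{eq:herglotz} with densities that are bounded in $L^2$ and depend arbitrarily on $k$.

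\begin{theorem}\label{thm:invisible}
Let $\sigma>1$ and $\Omega\in\Dom$, and let $(v_k)$ be a polynomially bounded family of incident fields, $v_k$ having wave number $k$. There are domains $\Omega_k\in\Dom$ with real-analytic boundaries such that, as $k\to\infty$,
\[
\Omega_k\to\Omega\quad\text{in }\Dom,
\qquad
\|u^\infty(\Omega_k,k,v_k)\|=O(k^{-N})\quad\text{for every }N.
\]
\end{theorem}

This is the case $z_k=0$ of the next theorem, which prescribes the scattered wave as well. Here and below $\nu$ is the outward unit normal.

\begin{theorem}\label{thm:prescribed}
Let $\sigma$, $\Omega$ and $(v_k)$ be as in Theorem~\ref{thm:invisible}, and let $\Sigma\subset\Omega$ be compact. Let $(z_k)$ be a polynomially bounded family of radiating solutions of $(\Delta+k^2)z_k=0$ in $\R^2\setminus\Sigma$, and suppose that $V_k=v_k+z_k$ satisfies
\begin{equation}\label{eq:flux}
\Im\int_{\partial\Omega}\overline{V_k}\,\partial_\nu V_k\,\dr s=0.
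\end{equation}
There are domains $\Omega_k\in\Dom$ with real-analytic boundaries such that, as $k\to\infty$,
\[
\Omega_k\to\Omega\quad\text{in }\Dom,
\qquad
\|u^\infty(\Omega_k,k,v_k)-z_k^\infty\|=O(k^{-N})\quad\text{for every }N.
\]
\end{theorem}

Condition \eqref{eq:flux} is conservation of energy, and every true total field satisfies it. For instance, $z_k$ may be the field scattered by a sound-soft disk placed inside $\Omega$. The transparent body $\Omega_k$ then imitates this smaller opaque one.

Baire's theorem turns these statements into properties of a single domain. The first corollary shows that the extinction limit fails generically.

\begin{corollary}\label{cor:plane}
Let $\sigma>1$, let $\mathcal K\subset[1,\infty)$ be unbounded, and let $d_0\in\Sone$. For every $\Omega$ in a dense $G_\delta$ subset of $\Dom$, the directions $d$ for which
\begin{equation}\label{eq:liminf}
\liminf_{\mathcal K\ni k\to\infty}k^N\,\|u^\infty(\Omega,k,e^{\ir kd\cdot x})\|=0
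\qquad\text{for every }N
\end{equation}
form a dense $G_\delta$ subset of $\Sone$ containing $d_0$.
\end{corollary}

\begin{proof}
For fixed $k$, the Lippmann--Schwinger equation shows that the far-field pattern is continuous in $(\Omega,d)$. Hence, for $j\in\mathbb N$, the set of pairs $(\Omega,d)$ for which its norm is less than $k^{-j}$ at some $k\in\mathcal K$ with $k>j$ is open. By Theorem~\ref{thm:invisible}, the section of this set at any fixed $d$ is dense in $\Dom$. Intersect these sections over all $j$ and over a countable dense set of directions containing $d_0$. For $\Omega$ in the intersection, the directions satisfying \eqref{eq:liminf} form a $G_\delta$ set that contains the countable dense set.
\end{proof}

The second corollary concerns the scattering matrix, the unitary operator on $L^2(\Sone)$ given by
\[
S_\Omega(k)g=g+\sqrt{2\pi k}\,e^{\ir\pi/4}\,u^\infty(\Omega,k,v_{g,k}).
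\]

\begin{corollary}\label{cor:matrix}
Let $\sigma>1$, and let $\Dom_0$ consist of the domains in $\Dom$ that contain the origin. For every $\Omega$ in a dense $G_\delta$ subset of $\Dom_0$,
\[
\liminf_{k\to\infty}\|S_\Omega(k)g-\tilde g\|=0
\qquad\text{for all }g,\tilde g\in L^2(\Sone)\text{ with }\|g\|=\|\tilde g\|.
\]
\end{corollary}

\begin{proof}
Let $g$ and $\tilde g$ be trigonometric polynomials of equal norm, with Fourier coefficients $g_n$ and $\tilde g_n$. In polar coordinates $(r,\varphi)$, put
\[
z_k=\frac12\sum_n\ir^n(\tilde g_n-g_n)H^{(1)}_n(kr)e^{\ir n\varphi}.
\]
Then $\sqrt{2\pi k}\,e^{\ir\pi/4}z_k^\infty=\tilde g-g$, and
\[
v_{g,k}+z_k=\frac12\sum_n\ir^n\left(g_nH_n^{(2)}(kr)+\tilde g_nH_n^{(1)}(kr)\right)e^{\ir n\varphi}.
\]
The flux of this field is proportional to $\|\tilde g\|^2-\|g\|^2=0$. Theorem~\ref{thm:prescribed} with $\Sigma=\{0\}$ and the argument of the preceding proof give the assertion for a countable dense set of such pairs. It extends to all pairs because $S_\Omega(k)$ is unitary.
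\end{proof}

\begin{remark}
We do not obtain exact non-scattering, and for plane waves this is impossible: by \cite{HV}, the norm in \eqref{eq:liminf} is never zero. Our results show that this theorem has no quantitative version with a polynomial bound. In the same way, the choice $\tilde g=g$ in Corollary~\ref{cor:matrix} shows that a generic domain is almost non-scattering for every Herglotz density at infinitely many wave numbers, in contrast with the finiteness theorems of \cite{VX21,VX25,X}.
\end{remark}

\begin{remark}
The effect is resonant. It requires a very large field near the boundary, and we obtain it only on very short intervals of wave numbers. For convex domains with $\sigma<1$, the non-trapping estimates of \cite{MS} exclude such fields. The proof also uses the fact that the boundary is a curve, and we make no claim in three dimensions.
\end{remark}

The mechanism is as follows. When $\sigma>1$, total internal reflection supports a wave that travels along the boundary almost without loss. We give this wave a very large amplitude. A very small corrugation of the boundary then acts as a source of order one, and we design this source to produce the desired field outside the body and no field in its bulk.

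Whispering gallery quasimodes for transparent obstacles were constructed by Popov and Vodev \cite{PV}; we derive the form we need by the boundary layer method of \cite{BB}. The use of an auxiliary surface wave to carry energy from the illuminated side to the shadow side comes from the engineering literature on metasurfaces \cite{EE,Kw}, where a surface impedance can be prescribed. Resonators have been used to achieve invisibility in waveguides \cite{CHN}, and media with a variable index that are invisible in finitely many directions were constructed in \cite{BCN}. In our problem only the shape may vary, and all directions of observation must be controlled.

The paper is organised as follows. In \S\ref{sec:mode} we construct the resonant field. In \S\ref{sec:transfer} we move the transmission conditions from a corrugated boundary to the fixed one, and explain how the corrugation supplies two independent controls. The linearised problem is solved in \S\ref{sec:linear} and the nonlinear one in \S\ref{sec:nonlinear}. In \S\ref{sec:far} we pass from the resulting approximate solution to the true far-field pattern. Two auxiliary lemmas are proved in the Appendix.

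\section{Construction of approximate solutions}\label{sec:construction}

After a dilation we may assume that $\Gamma=\partial\Omega$ has length $2\pi$. Near $\Gamma$ we use the arc length $s$ and the signed distance $y$, positive outside $\Omega$. Fix $y_0>0$ so small that these are coordinates on $\{|y|\le4y_0\}$ and this set does not meet $\Sigma$. If $K(s)>0$ is the curvature, then
\begin{equation}\label{eq:laplacian}
\Delta=\rho^{-1}\partial_y\,\rho\,\partial_y+(\rho^{-1}\partial_s)^2,\qquad\rho=1+K(s)y.
\end{equation}
We write
\[
h=1/k,\qquad m=\sqrt\sigma,\qquad c=\sigma-1,\qquad\lambda_0=\sqrt c.
\]
All functions in this section depend on $h$, and all estimates refer to $h\to0$. A smooth function is \emph{slow} if each of its derivatives, including that of order zero, is $O(1)$. It is \emph{tempered} if each derivative is $O(h^{-C})$ for some $C$, and \emph{negligible} if each derivative is $O(h^N)$ for all $N$.

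An \emph{exterior layer} is a tempered function $\psi$ on $\{y\ge0\}$ that vanishes for $y\ge y_0$ and has $(\Delta+k^2)\psi$ negligible. An \emph{interior layer} is a tempered function on $\{y\le0\}$ that vanishes for $y\le-y_0$ and has $(\Delta+\sigma k^2)\psi$ negligible. The superscripts $+$ and $-$ refer to the exterior and the interior. The \emph{Cauchy data} of $\psi$ are $(\psi,h\partial_y\psi)|_{y=0}$.

\subsection{The resonant starting field}\label{sec:mode}

We need a whispering gallery mode that travels in one direction and has no zeros on $\Gamma$.

\begin{lemma}\label{lem:mode}
There is a set $\mathcal R\subset(0,\infty)$ with $\operatorname{dist}(k,\mathcal R)=O(k^{1/3})$ as $k\to\infty$, and for $k\in\mathcal R$ there are layers $\psi_0^\pm$, with the following properties. Up to negligible errors, $\psi_0^+$ and $\psi_0^-$ have the same Cauchy data $(w,\zeta w)$. With $\omega=h\,\partial_sw/(\ir w)$, the functions
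\[
|w|,\qquad|w|^{-1},\qquad h^{-1/3}(\omega-m),\qquad h^{-1/3}(\zeta+\lambda_0)
\]
are slow. Moreover, $\psi_0^+=w(s)F_0(s,y/h)$, where $F_0(s,Y)-e^{-\lambda_0Y}$ and all its derivatives are $O(h^{1/3}(1+Y)^{-N})$ for every $N$.
\end{lemma}

\begin{proof}
Put $\tau=h^{1/3}$, $X=-y/\tau^2$ and $Y=y/h$. At first we let $s$ range over $\R$, and seek
\[
\psi_0^-=\tau^{-1}e^{\ir\Theta(s)}U(s,X),\qquad
\psi_0^+=e^{\ir\Theta(s)}W(s,Y),\qquad
\Theta(s)=mks+\tau^{-1}\int_0^s\theta .
\]
Here $U=\sum\tau^jU_j$, $W=\sum\tau^jW_j$ and $\theta=\sum\tau^j\theta_j$ are formal series with complex coefficients that are $2\pi$-periodic in $s$. By \eqref{eq:laplacian}, the two Helmholtz equations and the matching conditions become
\begin{gather*}
-U_{XX}+(2\sigma KX+2m\theta)U=\tau(\cdots),\qquad
-W_{YY}+\lambda_0^2W=\tau^2(\cdots),\\
U=\tau W,\qquad W_Y=-U_X\qquad\text{at }y=0.
\end{gather*}
The omitted terms are power series in $\tau$ whose coefficients are differential expressions in the unknowns, polynomial in $X$ or $Y$.

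Let $-a_1$ be the first zero of the Airy function, and let $A=(2\sigma K)^{1/3}$. At order zero we take
\[
U_0=\operatorname{Ai}(AX-a_1),\qquad 2m\theta_0=-a_1A^2,\qquad
W_0=\lambda_0^{-1}A\operatorname{Ai}'(-a_1)\,e^{-\lambda_0Y}.
\]
Thus $\theta_0$ is real and $W_0(s,0)\ne0$. At order $j\ge1$ we must solve
\[
(-\partial_X^2+2\sigma KX+2m\theta_0)U_j=-2m\theta_jU_0+G_j,\qquad U_j(s,0)=W_{j-1}(s,0),
\]
where $G_j$ is determined by earlier terms and decreases rapidly in $X$. For each $s$, the Dirichlet realisation of the operator on the left is self-adjoint, has compact resolvent, and has kernel spanned by $U_0$. There is therefore one solvability condition, and it determines $\theta_j(s)$. The solution orthogonal to $U_0$ is smooth in $s$ and rapidly decreasing in $X$. Then $W_j$ is the rapidly decreasing solution of a Neumann problem for $-\partial_Y^2+\lambda_0^2$. We sum the three series by Borel's lemma, continuously in $\tau$, and multiply $\psi_0^\pm$ by a cut-off in $y$. All the equations then hold up to negligible errors for $0\le s\le2\pi$, and $\Im\Theta$ is slow there.

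It remains to make $e^{\ir\Theta}$ periodic. Let $\psi_0=\psi_0^\pm$ for $\pm y>0$, and consider the tangential flux
\[
\Phi(s)=\int\rho^{-1}\Im(\overline{\psi_0}\,\partial_s\psi_0)\,\dr y.
\]
By \eqref{eq:laplacian} and the matching conditions, $\Phi'$ is negligible. The leading terms show that $\Phi(0)$ is bounded below by a positive multiple of $k$. Since $\Phi(2\pi)=|e^{\ir\Theta(2\pi)}|^2\Phi(0)$, the number $\Im\Theta(2\pi)$ is negligible. We remove it by adding a negligible constant to $\theta$. Now $\Theta(2\pi)=2\pi mk+O(k^{1/3})$ is real and continuous in $k$. Let $\mathcal R$ be the set of large $k$ for which $\Theta(2\pi)\in2\pi\Z$. The intermediate value theorem gives the bound on $\operatorname{dist}(k,\mathcal R)$. The other assertions follow from
\[
w=e^{\ir\Theta}W(s,0),\qquad \zeta=W_Y(s,0)/W(s,0),
\]
and the fact that $F_0$ is $W(s,Y)/W(s,0)$ times the cut-off.
\end{proof}

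For the rest of \S\ref{sec:construction} we assume that $k\in\mathcal R$.

\subsection{Transmission conditions on a corrugated boundary}\label{sec:transfer}

Let $\eps=h^M$, where $M$ is a large fixed number. From now on, \emph{$C$ denotes exponents that do not depend on $M$}. The constants implied by $O(\cdot)$ may depend on $M$.

We replace $\Gamma$ by the curve $y=h\eta(s)$, where $\eta$ is real and $\eta/\eps$ is tempered. Let $\psi^\pm$ be tempered functions on $\{|y|\le y_0\}$ such that $(\Delta+k^2)\psi^+$ is negligible for $y\ge0$ and $(\Delta+\sigma k^2)\psi^-$ is negligible for $y\le0$. We assume that the exponents in all these tempered bounds are independent of $M$. Write the Cauchy data of $\psi^\pm$ as $w\,\bc^\pm$, and put $\phi=\psi^+-\psi^-$.

By an \emph{$\eta$-operator} we mean a $2\times2$ matrix of polynomials in $h\partial_s$ whose coefficients are polynomials without constant term in $\eta,h\partial_s\eta,(h\partial_s)^2\eta,\dots$, with slow coefficients.

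\begin{lemma}\label{lem:transfer}
There are $\eta$-operators $\mathcal A_\eta$ and $\mathcal T_\eta$, independent of $M$ and of $\psi^\pm$, such that
\begin{equation}\label{eq:transfer}
w^{-1}(\phi,h\partial_y\phi)\big|_{y=h\eta}
=(I+\mathcal A_\eta)\left(\bc^+-\bc^--\mathcal T_\eta\bc^-\right)+O_{C^2}(\eps^7h^{-C}).
\end{equation}
Up to terms of degree at least three in $\eta$,
\begin{equation}\label{eq:T}
\mathcal T_\eta\begin{pmatrix}c_1\\c_2\end{pmatrix}
=\begin{pmatrix}\frac c2\eta^2c_1\\[1mm]-c\eta c_1-\frac c2\eta^2(c_2+hKc_1)\end{pmatrix}.
\end{equation}
\end{lemma}

\begin{proof}
In the variable $Y=y/h$, the equation
\[
\phi_{YY}+hK\rho^{-1}\phi_Y+(h\rho^{-1}\partial_s)^2\phi+\phi=c\,\psi^-
\]
and the Helmholtz equation for $\psi^-$ hold to infinite order at $Y=0$, up to negligible errors. They express all $Y$-derivatives of $\phi$ at $Y=0$ through $\bc^+-\bc^-$, $\bc^-$ and their derivatives in $s$. Division by $w$ only replaces $h\partial_s$ by $h\partial_s+\ir\omega$. In particular, at $Y=0$,
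\[
\phi_{YY}=c\psi^--hK\phi_Y-(h^2\partial_s^2+1)\phi,\qquad
\phi_{YYY}=c(\psi^-_Y-hK\psi^-)+\text{terms in }\phi,\ \phi_Y.
\]
Taylor's formula of order six shows that the left-hand side of \eqref{eq:transfer} equals
\[
(I+\mathcal A_\eta)(\bc^+-\bc^-)+\mathcal B_\eta\bc^-+O_{C^2}(\eps^7h^{-C})
\]
for some $\eta$-operators $\mathcal A_\eta$ and $\mathcal B_\eta$. Set $\mathcal T_\eta=-\sum_{j=0}^5(-\mathcal A_\eta)^j\mathcal B_\eta$. Then
\[
(I+\mathcal A_\eta)\mathcal T_\eta=-\mathcal B_\eta+\mathcal A_\eta^6\mathcal B_\eta,
\]
and the last term has degree at least seven in $\eta$. This proves \eqref{eq:transfer}. Up to terms of degree at least three,
\[
\mathcal B_\eta\begin{pmatrix}c_1\\c_2\end{pmatrix}
=\begin{pmatrix}\frac c2\eta^2c_1\\[1mm]c\eta c_1+\frac c2\eta^2(c_2-hKc_1)\end{pmatrix},
\qquad
\mathcal A_\eta\mathcal B_\eta\begin{pmatrix}c_1\\c_2\end{pmatrix}
=\begin{pmatrix}c\eta^2c_1\\[1mm]-chK\eta^2c_1\end{pmatrix},
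\]
which gives \eqref{eq:T}.
\end{proof}

Formula \eqref{eq:T} explains our choice of corrugation. To first order in $\eta$, a deformation produces a jump only in the normal derivative. We also need a jump in the field itself, since the bulk of the body is to stay dark. We obtain it from the mean square of a very fast oscillation, a device reminiscent of Nash's corrugations \cite{Na}. Let
\begin{equation}\label{eq:eta}
\eta=\eps^2a(s)+2\eps\gamma(s)\cos\ell s,\qquad \ell=\lceil h^{-3}\rceil,
\end{equation}
where the real functions $a$ and $\gamma$ vary on the scale $h$. Apply $\mathcal T_\eta$ to the data $(1,\zeta)$ of the resonant field and average over the fast oscillation. To leading order the result is $\eps^2(\beta,-\alpha-\zeta\beta)$, where
\begin{equation}\label{eq:controls}
\beta=c\gamma^2,\qquad\alpha=ca+hK\beta.
\end{equation}
We thus have two real controls, $\alpha$ and $\beta>0$. They need only cancel the part of the data that cannot be absorbed by evanescent waves.

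\subsection{The linearised problem}\label{sec:linear}

For $\mu\in\R$, let $S^\mu$ be the space of $h$-dependent functions $f(s)=\sum f_ne^{\ir ns}$ such that
\[
\sum_{n\in\Z}(1+|hn|)^p|f_n|=O(h^\mu)\qquad\text{for every }p.
\]
Slow functions belong to $S^0$, and $S^\mu S^{\mu'}\subset S^{\mu+\mu'}$. With $D=-\ir\partial_s$, a Fourier multiplier $q(hD)$ preserves $S^\mu$ whenever $q$ has at most polynomial growth; no smoothness of $q$ is needed.

The negligible functions are those in $\bigcap_\mu S^\mu$. In this subsection and the next, we identify functions on $\Gamma$ that differ by a negligible one. By Borel's lemma, a series whose terms have orders $\mu$ tending to infinity then has a well-defined sum. In particular, if a linear operator $E$ maps each $S^\mu$ to $S^{\mu+1/3}$, then $I+E$ is inverted by its Neumann series.

We say that $f$ \emph{lives in} a closed set $Z\subset\R$ if, for each $\delta>0$, the part of its Fourier series with $\operatorname{dist}(hn,Z)>\delta$ is negligible. This property is preserved by Fourier multipliers and by the sums just described. It is also preserved by multiplication by slow functions, whose Fourier coefficients decrease rapidly.

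The function $we^{\ir ns}$ has tangential frequency close to $k(m+\xi)$, where $\xi=hn$. Accordingly, put
\[
\xi_0=\frac{m-1}2,\qquad
\lambda_+(\xi)=\sqrt{(m+\xi)^2-1},\qquad
\lambda_-(\xi)=\sqrt{(m+\xi)^2-\sigma},
\]
and let $Z_+=[-\xi_0,\infty)$, $Z_-=[\xi_0,\infty)$ and $Z_0=[-\xi_0,\xi_0]$. The function $\lambda_\pm$ is bounded below by a positive constant on a neighbourhood of $Z_\pm$. We redefine it outside such a neighbourhood so that this holds on $\R$. Note that $\lambda_+(0)=\lambda_0$. Finally, let $B=h\ell$, so that $B\sim h^{-2}$.

The next lemma collects the evanescent waves that we use. It is proved in \S\ref{app:layers}.

\begin{lemma}\label{lem:layers}
\leavevmode
\begin{enumerate}
\item[\rm(a)] If $f\in S^\mu$ lives in $Z_\pm$, there is a layer on the side $\pm y\geq0$ with Cauchy data $w\,(f,\Lambda^\pm f)$. The operator $\Lambda^\pm$ is linear, $\Lambda^\pm f$ lives in every closed set in which $f$ lives, and
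\[
\Lambda^\pm f\in\mp\lambda_\pm(hD)f+S^{\mu+1/3}.
\]
\item[\rm(b)] There is a real-linear operator $\mathcal J$ on the real functions living in $Z_0$ such that, for $f\in S^\mu$,
\[
|w|^2\Im\left((\Lambda^+-\overline\zeta)f\right)=h\partial_s\,\mathcal Jf,\qquad
\mathcal Jf\in|w|^2\Upsilon(hD)f+S^{\mu+1/3},
\]
where
\[
\Upsilon(\xi)=\frac12\sum_\pm\frac{2m\pm\xi}{\lambda_0+\lambda_+(\pm\xi)}.
\]
\item[\rm(c)] If $j\in\Z\setminus\{0\}$ is fixed and $f\in S^\mu$, there is a layer on the side $\pm y\geq0$ with Cauchy data $we^{\ir j\ell s}(f,B\Lambda_j^\pm f)$. The operator $\Lambda_j^\pm$ is linear, and $\Lambda_j^\pm f\in\mp|j|f+S^{\mu+2}$.
\end{enumerate}
The derivatives of order $p$ of the layers in {\rm(a)} and {\rm(c)} are $O(h^{\mu-3p})$.
\end{lemma}

The linearised problem has one solvability condition, which expresses conservation of energy. We suspend it by adding a real constant $b$ to the unknowns.

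\begin{proposition}\label{prop:linear}
Consider the system
\begin{equation}\label{eq:linear}
\begin{aligned}
f^+-f^--\beta&=G_1,\\
\Lambda^+f^+-\Lambda^-f^-+\alpha+\zeta\beta-\ir b&=G_2
\end{aligned}
\end{equation}
for functions $f^\pm$ living in $Z_\pm$, real functions $\alpha$ and $\beta$, and a real constant $b$.
\begin{enumerate}
\item[\rm(i)] There is a real-linear operator $\mathcal G$ that assigns to any $G_1,G_2\in S^\mu$ a solution with all components in $S^{\mu-1}$.
\item[\rm(ii)] The homogeneous system has a solution $\mathbf x_*$ with all components in $S^0$ and with $\beta\in|w|^{-2}+S^{1/3}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Subtract $\overline\zeta$ times the first equation from the second. The controls then enter the two equations through the real functions $-\beta$ and $\alpha+2\beta\Re\zeta$. The real parts of the equations therefore determine $\beta$ and $\alpha$, and we need only solve the imaginary parts. These have the form
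\begin{equation}\label{eq:imag}
\mathcal M(f^+,f^-):=\Im\begin{pmatrix}f^+-f^-\\(\Lambda^+-\overline\zeta)f^+-(\Lambda^--\overline\zeta)f^-\end{pmatrix}
=Q+\begin{pmatrix}0\\b\end{pmatrix},
\end{equation}
where $Q$ is a given pair of real functions in $S^\mu$.

We first remove the frequencies $|\xi|>\xi_0$. By Lemmas~\ref{lem:mode} and~\ref{lem:layers}(a), the principal part of the operator inside $\Im$ has symbol
\[
\mathsf M=\begin{pmatrix}1&-1\\\lambda_0-\lambda_+&-\lambda_0-\lambda_-\end{pmatrix},
\qquad\det\mathsf M=-(\lambda_++\lambda_-).
\]
Let $\Pi$ and $\Pi_0$ be the Fourier projections onto $hn>\xi_0$ and $|hn|\le\xi_0$. For a real pair $Q'$, the pair $\mathcal G_1Q'=2\ir\,\mathsf M(hD)^{-1}\Pi Q'$ lives in $Z_-\subset Z_+$. Since $\Im(2\ir\Pi Q')=Q'-\Pi_0Q'$, we have
\[
\mathcal M\mathcal G_1+\Pi_0=I+E,
\]
where $E$ raises the order by $1/3$. With $Q'=(I+E)^{-1}Q$ we obtain $Q=\mathcal M\mathcal G_1Q'+\Pi_0Q'$. It therefore suffices to solve \eqref{eq:imag} when $Q=(Q_1,Q_2)$ lives in $Z_0$.

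In that case take $f^-=0$ and $f^+=\ir Q_1+f$, where $f$ is real and lives in $Z_0$. The first equation in \eqref{eq:imag} holds. By Lemma~\ref{lem:layers}(b), the second becomes
\begin{equation}\label{eq:transport}
h\partial_s\,\mathcal Jf=|w|^2(Q_3+b),\qquad
Q_3=Q_2-\Re\left((\Lambda^+-\overline\zeta)Q_1\right).
\end{equation}
Choose $b$ so that the right-hand side has mean zero. Applying $(h\partial_s)^{-1}$ to it gives a real element of $S^{\mu-1}$ that lives in $Z_0$. The function $\Upsilon$ is even and is positive near $Z_0$, so a Neumann series inverts $\mathcal J$ on such functions. This proves (i).

For (ii), take $f^-=0$, $b=0$, and let $f^+$ be the real solution of $\mathcal Jf^+=\Upsilon(0)$. It satisfies \eqref{eq:transport} with $Q_3=0$, and $\beta=f^+$. Since $|w|^{-2}$ is slow and $\Upsilon$ is smooth near zero, we have $\mathcal J|w|^{-2}\in\Upsilon(0)+S^{1/3}$. Hence $f^+\in|w|^{-2}+S^{1/3}$.
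\end{proof}

\subsection{The nonlinear problem}\label{sec:nonlinear}

We can now construct the corrugated domain. Let $\mathcal O=\Omega\cup\{|y|<3y_0\}$, and let $\Omega^\eta$ be the domain bounded by the curve $y=h\eta(s)$.

\begin{proposition}\label{prop:approximate}
For $k\in\mathcal R$, let $V$ solve $(\Delta+k^2)V=0$ on a fixed neighbourhood of $\{|y|\le3y_0\}$. Assume that $V$ is bounded there by a power of $k$ and satisfies \eqref{eq:flux}. There is an exponent $C$ such that the following holds for every sufficiently large $M$, with $\eps=h^M$. There is a smooth real function $\eta$ with
\[
\|\eta\|_{C^p}=O(\eps h^{-3p})\qquad\text{for every }p,
\]
and there is $\psi\in H^2(\mathcal O)$, equal to $V$ for $y\ge y_0$, with
\begin{equation}\label{eq:approximate}
\|\psi\|_{L^2(\mathcal O)}=O(\eps^{-3}h^{-C}),\qquad
\|(\Delta+k^2n_{\Omega^\eta})\psi\|_{L^2(\mathcal O)}=O(\eps^4h^{-C}).
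\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the equations.} Let $\mathcal S^\mu$ be the space of trigonometric polynomials in an auxiliary variable $\chi$ that have coefficients in $S^\mu$ and degree bounded in $h$. They are evaluated at $\chi=\ell s$. Thus $h\partial_s$ acts as $h\partial_s+B\partial_\chi$ and maps $\mathcal S^\mu$ to $\mathcal S^{\mu-2}$. We denote the mean over $\chi$ by $\langle\cdot\rangle$. On elements of mean zero, let $\widetilde\Lambda^\pm$ act on the $j$th coefficient as $\Lambda_j^\pm$.

Our unknown is $\mathbf x=(f^\pm,\alpha,\beta,b,\tilde f^\pm)$. Here $f^\pm,\alpha,\beta,b\in S^0$ are as in Proposition~\ref{prop:linear}, with $\beta\in|w|^{-2}+S^{1/3}$, and $\tilde f^\pm\in\mathcal S^0$ have mean zero. We define $a$, $\gamma$ and $\eta$ by \eqref{eq:controls} and \eqref{eq:eta}. The square root $\gamma=\sqrt{\beta/c}$ is given by the binomial series in $|w|^2\beta-1\in S^{1/3}$. Hence $\gamma\in S^0$, and a change of $\beta$ in $S^\mu$ changes $\gamma$ by an element of $S^\mu$.

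By adding layers from Lemma~\ref{lem:layers} to $\psi_0^-$ and to $\psi_0^++\eps^3V$, we obtain functions $\psi^\pm$ with Cauchy data $w\,\bc^\pm$, where
\begin{align*}
\bc^-&=(1,\zeta)+\eps\,(B^{-1}\tilde f^-,\widetilde\Lambda^-\tilde f^-)+\eps^2(f^-,\Lambda^-f^-),\\
\bc^+&=(1,\zeta)+\eps\,(B^{-1}\tilde f^+,\widetilde\Lambda^+\tilde f^+)+\eps^2(f^+,\Lambda^+f^+)+\eps^3w^{-1}(V,h\partial_yV)|_{y=0}.
\end{align*}
Interior elliptic estimates show that $w^{-1}(V,h\partial_yV)|_{y=0}$ belongs to $S^{-C}$. In view of Lemma~\ref{lem:transfer}, we wish to solve
\begin{equation}\label{eq:nonlinear}
\bc^+-\bc^--\mathcal T_\eta\bc^-=(0,\ir\eps^2b).
\end{equation}
Insert \eqref{eq:T}, and separate the mean from the oscillating part. Divide the mean by $\eps^2$, and divide the two components of the oscillating part by $\eps B^{-1}$ and $\eps$, respectively. Since $\frac c2(2\gamma\cos\chi)^2=\beta(1+\cos2\chi)$, the result is
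\begin{align}
f^+-f^--\beta&=\mathcal P_1,&
\Lambda^+f^+-\Lambda^-f^-+\alpha+\zeta\beta-\ir b&=\mathcal P_2,\label{eq:low}\\
\tilde f^+-\tilde f^-&=\mathcal P_3,&
\widetilde\Lambda^+\tilde f^+-\widetilde\Lambda^-\tilde f^-+2c\gamma\cos\chi&=\mathcal P_4.\label{eq:high}
\end{align}
The expression $\mathcal P_2$ contains the term $-2cB^{-1}\langle\gamma\tilde f^-\cos\chi\rangle$. Every other term of the $\mathcal P_j$ carries a positive power of $\eps$. It is otherwise a product of a coefficient in $S^{-C}$ with a bounded number of derivatives of $a$, $\gamma\cos\chi$, $f^-$, $\Lambda^-f^-$, $\tilde f^-$ and $\widetilde\Lambda^-\tilde f^-$, projected onto its mean or oscillating part. Recall that $B^{-1}=O(h^2)$. Thus, if $M$ is large enough,
\begin{equation}\label{eq:contraction}
\mathcal P_j(\mathbf x)\in\mathcal S^2,\qquad
\mathcal P_j(\mathbf x)-\mathcal P_j(\mathbf x')\in\mathcal S^{\mu+2}\quad\text{whenever }\mathbf x-\mathbf x'\in\mathcal S^\mu.
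\end{equation}

\emph{Step 2: iteration.} Given $\mathbf x$, we define the next approximation in two stages. Its components $(f^\pm,\alpha,\beta,b)$ are
\[
\mathbf x_*+\mathcal G\left(\mathcal P_1(\mathbf x),\mathcal P_2(\mathbf x)\right).
\]
They differ from $\mathbf x_*$ by elements of $S^1$, so again $\beta\in|w|^{-2}+S^{1/3}$. Its components $\tilde f^\pm$ solve \eqref{eq:high} with the new $\gamma$ and with right-hand sides $\mathcal P_3(\mathbf x)$ and $\mathcal P_4(\mathbf x)$. This is possible without loss of order: by Lemma~\ref{lem:layers}(c), the principal part of \eqref{eq:high} on the $j$th harmonic is the invertible matrix
\[
\begin{pmatrix}1&-1\\-|j|&-|j|\end{pmatrix}.
\]
Start from $\mathbf x_*$ and $\tilde f^\pm=0$. By \eqref{eq:contraction} and Proposition~\ref{prop:linear}(i), the difference of consecutive approximations gains one power of $h$ at each step. So does the error in \eqref{eq:low}--\eqref{eq:high}. After finitely many steps, \eqref{eq:nonlinear} holds up to an error in $\mathcal S^{7M}$, and we stop there.

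The unknowns have order zero for every $M$. This gives the stated bound for $\eta$, and shows that $\psi^\pm$ are tempered with exponents independent of $M$. Extend the layers across $\Gamma$ by an extension operator that is bounded in every $C^p$. Then $\psi^\pm$ satisfy their Helmholtz equations to infinite order on $\Gamma$, up to negligible errors. By Taylor's formula,
\begin{equation}\label{eq:residual}
\begin{aligned}
(\Delta+\sigma k^2)\psi^-&=O(\eps^7h^{-C})&&\text{in }\Omega^\eta,\\
(\Delta+k^2)\psi^+&=O(\eps^7h^{-C})&&\text{in }\mathcal O\setminus\Omega^\eta.
\end{aligned}
\end{equation}
For $\phi=\psi^+-\psi^-$, Lemma~\ref{lem:transfer} gives
\begin{equation}\label{eq:mismatch}
w^{-1}(\phi,h\partial_y\phi)\big|_{y=h\eta}
=\ir\eps^2b\left((0,1)+O_{C^2}(\eps h^{-C})\right)+O_{C^2}(\eps^7h^{-C}).
\end{equation}

\emph{Step 3: conservation of energy.} We have $\psi^-=0$ for $y\le-y_0$ and $\psi^+=\eps^3V$ for $y\ge y_0$. Green's identity, \eqref{eq:residual} and \eqref{eq:flux} therefore show that the fluxes of both $\psi^-$ and $\psi^+$ through $\partial\Omega^\eta$ are $O(\eps^7h^{-C})$. On this curve $\psi^-=w+O(\eps h^{-C})$, and $\nu$ differs from $\partial_y$ by $O(\eps h^{-C})$. By \eqref{eq:mismatch}, $h$ times the difference of the two fluxes is
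\[
h\Im\int_{\partial\Omega^\eta}\left(\overline{\psi^-}\,\partial_\nu\phi+\overline\phi\,\partial_\nu\psi^+\right)
=\eps^2b\left(\int_\Gamma|w|^2\,\dr s+O(\eps h^{-C})\right)+O(\eps^7h^{-C}).
\]
For large $M$ it follows that $\eps^2b=O(\eps^7h^{-C})$. Hence $\phi_1(s)=\phi(s,h\eta(s))$ and $\phi_2(s)=\partial_y\phi(s,h\eta(s))$ are $O(\eps^7h^{-C})$ in $C^2$.

Let $\varrho_0\in C_c^\infty(-y_0,y_0)$ equal one near zero. Put $\psi=\eps^{-3}\psi^-$ in $\Omega^\eta$, and
\[
\psi=\eps^{-3}\left(\psi^+-\varrho_0(y)\left(\phi_1+(y-h\eta)\phi_2\right)\right)
\qquad\text{in }\mathcal O\setminus\Omega^\eta.
\]
The two expressions and their gradients agree on $\partial\Omega^\eta$, so $\psi\in H^2(\mathcal O)$. The estimates \eqref{eq:approximate} follow from the tempered bounds, from \eqref{eq:residual}, and from the bounds for $\phi_1$ and $\phi_2$.
\end{proof}

\section{From approximate solutions to far-field patterns}\label{sec:far}

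A small residual does not by itself give a small error in the far field, because the solution operator can be larger than every power of $k$ at the wave numbers we are using. We overcome this by averaging over a very short interval of wave numbers, or equivalently of dilations. That trapping is harmless for most frequencies is the theme of \cite{LSW}. We need only the following elementary inequality, proved in \S\ref{app:average}.

\begin{lemma}\label{lem:average}
Let $\Omega'$ be a bounded domain and $\sigma>1$. For compactly supported $F\in L^2(\R^2)$, let $\mathcal F_\kappa F$ be the far-field pattern of the radiating solution of $(\Delta+\kappa^2n_{\Omega'})W=-F$. Then
\[
\int_0^\infty\kappa^2\|\mathcal F_\kappa F\|^2\,\dr\kappa\le\frac\pi2\|F\|_{L^2}^2.
\]
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{thm:invisible} and~\ref{thm:prescribed}]
An entire solution satisfies \eqref{eq:flux} by Green's identity, so it suffices to prove Theorem~\ref{thm:prescribed}.

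For each large $k$, choose $k_*\in\mathcal R$ with $k_*=k+O(k^{1/3})$. Put $h=1/k_*$ and $R=k_*/k$, so that $R\to1$. For $t$ close to one, the function $V^t(x)=V_k(tRx)$ solves the Helmholtz equation with wave number $tk_*$ near $\{|y|\le3y_0\}$. It is bounded there by a power of $k$, as is $\partial_tV^t$, and its flux through $\Gamma$ is zero. Fix a large $M$ and apply Proposition~\ref{prop:approximate} to $V^1$, which gives $\eta$ and $\psi$. The families are now indexed by $k$ rather than by $h$, which makes no difference to \S\ref{sec:construction}.

Let $\varrho$ be a smooth function on $\mathcal O$ that vanishes in $\Omega\cup\{|y|\le y_0\}$ and equals one for $y\ge2y_0$. For $t\in I=[1,1+\eps^7]$, define
\[
\psi^t=\psi+\varrho\,(V^t-V^1),\qquad F^t=(\Delta+t^2k_*^2n_{\Omega^\eta})\psi^t.
\]
For $y\ge2y_0$ we have $\psi^t=V^t$ and $F^t=0$. By \eqref{eq:approximate},
\begin{equation}\label{eq:sources}
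\|F^1\|_{L^2}=O(\eps^4h^{-C}),\qquad
\sup_{t\in I}\|\partial_tF^t\|_{L^2}=O(\eps^{-3}h^{-C}).
\end{equation}
Write $v^t(x)=v_k(tRx)$ and $z^t(x)=z_k(tRx)$. The function $\psi^t-v^t$, continued by $z^t$ outside $\mathcal O$, is radiating. Comparison with \eqref{eq:scattering} gives
\[
u^\infty(\Omega^\eta,tk_*,v^t)-(z^t)^\infty=\mathcal F_{tk_*}F^t,
\]
where $\mathcal F$ is formed with $\Omega'=\Omega^\eta$.

For $t\in I$ we have
\[
\|\mathcal F_{tk_*}F^t\|\le\|\mathcal F_{tk_*}F^1\|+\int_I\|\mathcal F_{tk_*}\partial_{t'}F^{t'}\|\,\dr t'.
\]
The sources on the right do not depend on $t$. Take the $L^2(I)$ norm in $t$, and use Minkowski's inequality, Lemma~\ref{lem:average} and \eqref{eq:sources}. This yields
\[
\left(\int_I\|\mathcal F_{tk_*}F^t\|^2\,\dr t\right)^{1/2}
\le2\left(\|F^1\|_{L^2}+\eps^7\sup_{t\in I}\|\partial_tF^t\|_{L^2}\right)=O(\eps^4h^{-C}).
\]
As $I$ has length $\eps^7$, there is $t\in I$ with $\|\mathcal F_{tk_*}F^t\|=O(\eps^{1/2}h^{-C})$.

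For this $t$, let $\Omega_{k,M}=tR\,\Omega^\eta$. The dilation restores the wave number $k$ and the fields $v_k$ and $z_k$, and it multiplies far-field patterns by $(tR)^{1/2}$. Therefore
\[
\|u^\infty(\Omega_{k,M},k,v_k)-z_k^\infty\|=O(k^{C-M/2}),\qquad
\|h\eta\|_{C^p}=O(k^{3p-1-M}),\qquad tR\to1.
\]
Since $C$ does not depend on $M$, for each integer $N\ge2$ we can choose first $M$ and then $k_N$ with the following property. For every $k\ge k_N$, the far-field error is less than $k^{-N}$, the boundary of $\Omega_{k,M}$ has positive curvature, and its parametrisation by $s$ is within $1/N$ of that of $\Gamma$ in $C^N$. We may assume that $k_N$ increases to infinity. For $k_N\le k<k_{N+1}$, let $\Omega_k$ be the domain so obtained.

Finally, for fixed $k$ the far-field pattern depends continuously on the domain. We may thus replace the support function of each $\Omega_k$ by a sufficiently close trigonometric polynomial, which makes the boundary real analytic.
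\end{proof}

\appendix
\section{Auxiliary results}

\subsection{Evanescent layers}\label{app:layers}

\begin{proof}[Proof of Lemma~\ref{lem:layers}]
We treat exterior layers. For interior ones, reverse the sign of $y$ and replace $k^2$ by $\sigma k^2$. Modify $\rho$ for $y\ge y_0$ so that $\rho$, $\rho^{-1}$ and their derivatives are bounded on $\{y\ge0\}$. Let $L^\mu$ be the space of functions $F(s,Y)=\sum F_n(Y)e^{\ir ns}$, $Y\ge0$, with
\[
\sum_n(1+|hn|)^p\sup_{Y\ge0}(1+Y)^p|\partial_Y^qF_n(Y)|=O(h^\mu)\qquad\text{for all }p,q.
\]
The notion of living in a set extends to $L^\mu$ in the obvious way.

(a) With $Y=y/h$, formula \eqref{eq:laplacian} gives
\[
w^{-1}h^2(\Delta+k^2)(wF)=\left(\rho^{-1}\partial_Y\rho\,\partial_Y-\left(\rho^{-1}(hD+\omega)\right)^2+1\right)F=(P_0+P_1)F,
\]
where $P_0=\partial_Y^2-(hD+m)^2+1$. Since $\rho-1=O(hY)$ and $h^{-1/3}(\omega-m)$ is slow, $P_1$ maps $L^\mu$ to $L^{\mu+1/3}$ and preserves the sets in which a function lives. On functions living in $Z_+$, we have $P_0=\partial_Y^2-\lambda_+(hD)^2$ up to negligible errors.

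The last operator, with the Dirichlet condition at $Y=0$, has an inverse $T$ that acts on the $n$th Fourier coefficient through the kernel
\[
-\frac1{2\lambda}\left(e^{-\lambda|Y-Y'|}-e^{-\lambda(Y+Y')}\right),\qquad\lambda=\lambda_+(hn).
\]
As $\lambda_+$ is bounded below and grows linearly, $T$ preserves $L^\mu$. The sum
\[
F=\sum_{j\ge0}(-TP_1)^je^{-\lambda_+(hD)Y}f\ \in\ e^{-\lambda_+(hD)Y}f+L^{\mu+1/3}
\]
satisfies $(P_0+P_1)F=0$ and $F|_{Y=0}=f$ up to negligible errors. The layer is $wF(s,y/h)$ multiplied by a cut-off in $y$, and $\Lambda^+f=\partial_YF|_{Y=0}$.

(b) Let $E=wF$ be the layer just constructed, and let $E_0=\psi_0^+=wF_0$. By \eqref{eq:laplacian}, the expression
\[
\partial_y\left(\rho\,(\overline{E_0}\,\partial_yE-E\,\partial_y\overline{E_0})\right)
+\partial_s\left(\rho^{-1}(\overline{E_0}\,\partial_sE-E\,\partial_s\overline{E_0})\right)
\]
is negligible. Integrating it over $y>0$ gives $|w|^2(\Lambda^+-\overline\zeta)f=h\partial_s\,\mathcal If$, where
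\[
\mathcal If=|w|^2\int_0^\infty\rho^{-1}\left(\overline{F_0}\,(h\partial_s+\ir\omega)F-F\,\overline{(h\partial_s+\ir\omega)F_0}\right)\dr Y.
\]
The function $\mathcal If$ lives wherever $f$ does. Replacing $\rho$, $\omega$, $F_0$ and $F$ by their leading terms, we find
\[
\mathcal If\in\ir|w|^2\,\frac{2m+hD}{\lambda_0+\lambda_+(hD)}\,f+S^{\mu+1/3}.
\]
Set $\mathcal Jf=\Im\mathcal If$. For real $f$ and a real symbol $q$, we have $\Re(q(hD)f)=\frac12(q(hD)+q(-hD))f$, which gives the stated principal part.

(c) Now put $Y=\ell y$. Then
\begin{multline*}
(we^{\ir j\ell s})^{-1}\ell^{-2}(\Delta+k^2)(we^{\ir j\ell s}F)\\
=\left(\rho^{-1}\partial_Y\rho\,\partial_Y-\left(\rho^{-1}\left(j+B^{-1}(hD+\omega)\right)\right)^2+B^{-2}\right)F.
\end{multline*}
This operator differs from $\partial_Y^2-j^2$ by one that maps $L^\mu$ to $L^{\mu+2}$. The construction in (a) therefore applies with $\lambda=|j|$ and with no restriction on $f$, and we set $\Lambda_j^+f=\partial_YF|_{Y=0}$.

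In both (a) and (c), each derivative in $s$ or $y$ costs a factor $O(h^{-3})$ at most.
\end{proof}

\subsection{An average bound for the far field}\label{app:average}

\begin{proof}[Proof of Lemma~\ref{lem:average}]
Write $n=n_{\Omega'}$. The operator $P=-n^{-1}\Delta$, with domain $H^2(\R^2)$, is self-adjoint in $L^2(\R^2,n\,\dr x)$; denote the inner product by $(\cdot,\cdot)_n$. By the limiting absorption principle, $W$ is the limit in $L^2_{\mathrm{loc}}$ of $(P-\kappa^2-\ir\delta)^{-1}(F/n)$ as $\delta\downarrow0$. Green's identity on large disks gives
\[
\kappa\|\mathcal F_\kappa F\|^2=\Im\int W\overline F\,\dr x
=\lim_{\delta\downarrow0}\Im\left((P-\kappa^2-\ir\delta)^{-1}(F/n),F/n\right)_n.
\]
By the spectral theorem, the expression under the limit is non-negative, and its integral with respect to $\kappa^2$ is at most $\pi(F/n,F/n)_n\le\pi\|F\|_{L^2}^2$. Fatou's lemma completes the proof.
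\end{proof}

\end{document}
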